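\documentclass[11pt,reqno]{amsart}
\usepackage{a4wide,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\bbZ}{\mathbb Z}\newcommand{\bbR}{\mathbb R}
\newcommand{\bbP}{\mathbb P}\newcommand{\bbE}{\mathbb E}
\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}\newcommand{\cH}{\mathcal H}\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}\newcommand{\cR}{\mathcal R}
\newcommand{\fh}{\mathfrak h}\newcommand{\bs}{\mathbf s}\newcommand{\one}{\mathbf 1}

\begin{document}
\title[Critical disconnection for the long-range harmonic crystal]{Critical disconnection and universality for the planar harmonic crystal with long-range conductances}
\author{Claude}
\date{Autonomous unpublished manuscript}

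\begin{abstract}
We study level-set percolation for Gaussian fields on $\bbZ^2$ with covariance of order $|x|^{-a}$, perturbed by independent impurities. The class includes the harmonic crystal with long-range conductances. For all small $a>0$ we prove that, at level $\alpha_*+sN^{-a/2}$, the probability of disconnecting a body of size $N$ from an enclosing contour converges to a non-degenerate limit, at a polynomial rate. The limit is the same for all fields in the class, and is invariant under rotations and covariant under dilations. In particular the correlation length is asymptotic to a multiple of $|\alpha-\alpha_*|^{-2/a}$, as predicted by Weinrib and Halperin. The proof uses no exact solvability. It rests on a mixing estimate at the pivotal site whose exponent stays positive as $a\to0$.
\end{abstract}
\maketitle

\section{Introduction}

Away from criticality, level-set percolation of a strongly correlated Gaussian field is governed by potential theory. Take the harmonic crystal on $\bbZ^d$, $d\ge3$, and a level $\alpha$ below the critical level $\alpha_*$. The probability that the set above $\alpha$ fails to connect a regular body of size $N$ to an enclosing box decays exponentially in $(\alpha_*-\alpha)^2N^{d-2}$, at a rate given by a capacity \cite{Sz,Ni,DGRS}. Chiarini and Nitzschner \cite{CN} proved bounds of this form for random conductances. The impurities enter their bounds only through critical levels and a homogenized capacity.

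Such results say nothing when $(\alpha-\alpha_*)^2N^{d-2}$ stays bounded. Weinrib and Halperin \cite{WH,We} predicted that this regime is exactly the critical window. More generally, suppose that the covariance decays like $|x|^{-a}$ with $a$ small enough ($a<3/2$ in the plane). Then the correlation length should diverge like $|\alpha-\alpha_*|^{-2/a}$, and the critical behavior should depend only on $a$ and the dimension. To our knowledge this exponent has been proved only for the free field on cable systems, where exact identities are available \cite{DPR}. For other strongly correlated fields one knows sharpness, with a polynomial bound on the window in the plane \cite{Mu}, and off-critical decay rates \cite{MS}; see also \cite{CMN} on disconnection. Here we prove the prediction in the plane for small $a$, together with the existence and universality of the limit inside the window.

\medskip
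We now describe the model. Let $a\in(0,1)$, let $W$ be a white noise on $\bbR^2\times(0,\infty)$, and let $g_v(y)=(2\pi v)^{-1}e^{-|y|^2/2v}$. We consider fields
\begin{equation}\label{model}
\varphi_x=\int \mathsf k(y-x,v)\,W(dy,dv)+\epsilon_x,\qquad x\in\bbZ^2 .
\end{equation}
The kernel $\mathsf k\ge0$ is square integrable and invariant in $y$ under the symmetries of the square, and it satisfies
\begin{equation}\label{kernel}
\int_{v>T}\big(\mathsf k(y,v)-v^{-a/4}g_v(y)\big)^2+\int_{v\le T,\ |y|_\infty>T}\mathsf k(y,v)^2=O(1/T).
\end{equation}
The impurities $\epsilon_x$ are i.i.d.\ and independent of $W$. Each is a Lipschitz function of a standard Gaussian variable, for instance zero or uniform.

There are two main examples. Let $p_v=e^{v\Delta/2}$ be the heat kernel of $\bbZ^2$ and $[y]$ the site nearest to $y$. The kernel $v^{-a/4}p_v(0,[y])$ satisfies \eqref{kernel} by the local limit theorem. It gives the covariance $\Gamma(1-\frac a2)(-\Delta)^{-1+a/2}$, which is that of a harmonic crystal with positive conductances of order $|x-y|^{a-4}$. The kernel $v^{-a/4}e^{-1/8v}g_v(y)$ gives a multiple of the Cauchy covariance $(1+|x|^2)^{-a/2}$.

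Let $E^{\ge\alpha}=\{x:\varphi_x\ge\alpha\}$, and let $\alpha_*$ be the infimum of the levels at which $E^{\ge\alpha}$ has a.s.\ no infinite nearest-neighbor cluster. Let $A,S\subseteq\bbR^2$ be disjoint closures of non-empty open sets with Lipschitz boundary, with $A$ and $\bbR^2\setminus S$ bounded. For real $N\ge1$ put $A_N=NA\cap\bbZ^2$ and $S_N=NS\cap\bbZ^2$. The disconnection event is
\[
\cD_N^\alpha=\{\text{no nearest-neighbor path in $E^{\ge\alpha}$ joins $A_N$ to $S_N$}\}.
\]

\begin{theorem}\label{main}
There are $a_0,c>0$ such that for all $a\in(0,a_0)$ and $A,S$ as above there is a real-analytic increasing bijection $\mathsf p_{A,S}:\bbR\to(0,1)$ with the following property. For every field \eqref{model}, $\alpha_*$ is finite and
\begin{equation}\label{conv}
\sup_{s\in\bbR}\Big|\bbP\big[\cD_N^{\alpha_*+sN^{-a/2}}\big]-\mathsf p_{A,S}(s)\Big|=O(N^{-c}).
\end{equation}
The function $\mathsf p_{A,S}$ depends neither on $\mathsf k$ nor on the impurities. It is unchanged when an isometry of the plane is applied to $(A,S)$, and $\mathsf p_{\lambda A,\lambda S}(s)=\mathsf p_{A,S}(\lambda^{a/2}s)$ for $\lambda>0$.
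\end{theorem}

\begin{cor}\label{exponent}
Let $a<a_0$. Almost surely $E^{\ge\alpha_*}$ has no infinite cluster. Moreover, let $\delta<\mathsf p_{A,S}(0)<1-\delta$ with $\delta>0$, and define $s_\pm$ by $\mathsf p_{A,S}(s_-)=\delta$ and $\mathsf p_{A,S}(s_+)=1-\delta$. Then the correlation length $\xi(\alpha)=\sup\{N:\bbP[\cD^\alpha_N]\in[\delta,1-\delta]\}$ satisfies
\[
\xi(\alpha)\sim\Big|\frac{s_\pm}{\alpha-\alpha_*}\Big|^{2/a}\qquad\text{as }\alpha-\alpha_*\to0^\pm .
\]
\end{cor}

Our $a_0$ is not explicit, and we do not reach the conjectured value $3/2$. The proof is planar, so it does not cover the nearest-neighbor crystal in $d\ge3$.

\medskip
Let us comment on the proof. We first show that the window has width $N^{-a/2}$. For this we apply the inequality of \cite{OSSS} to a decomposition of the field by scales, following Muirhead \cite{Mu}. We bound influences by Gaussian isoperimetry as in \cite{DM}, and explore interfaces as in \cite{SSt}. The point is that two arms of different colors have an exponent which does not vanish as $a\to0$.

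We then switch off the short-range part of the field continuously, in the spirit of \cite{AG,DKKMO}. The derivative of the level at which $A_N$ and $S_N$ become connected is the value of the short-range part at the pivotal site. We show that its conditional mean is constant up to an error $N^{-c}$, with $c$ independent of $a$. For small $a$ this error is much smaller than the window, so the short-range part only shifts the critical level. The mixing estimate is a relative of Kesten's separation of arms \cite{Ke}, of the coupling of four-arm measures in \cite{GPS}, and of the height gap lemma of \cite{SS}. Here arms are glued by Cameron--Martin shifts, and their separation comes from a multi-scale version of the argument of Aizenman, Kesten and Newman \cite{AKN}.

Section~\ref{s2} sets up a Markov representation of the field. Section~\ref{s3} identifies the critical window. Section~\ref{s4} treats the separation of interfaces and Section~\ref{s5} the mixing estimate. Section~\ref{s6} concludes the proofs.

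Constants $c,C,K,\dots$ depend only on the parameters indicated. In particular they do not depend on $a$, on the level, or on the parameters $T,t$ introduced below. Constants $C_*$ and $T_0$ may also depend on $a$, $\mathsf k$, the impurities, $A$ and $S$.

\section{Notation and preliminary results}\label{s2}

In this section we introduce a local Markov field whose traces approximate $\varphi$, and collect its basic properties. We write $\sigma(r)=r^{-a/2}$, $L=2^{12}$ and $Q(x,r)=x+[-r,r]^2$. We call $Z(x,r)=(x+(-r,r)^2)\times[0,r^2)$ the cylinder of radius $r$ over $x$.

For $u\ge0$ define the random distribution
\begin{equation}\label{U}
U(x,u)=\int_{v>u}v^{-a/4}g_{v-u}(x-y)\,W(dy,dv).
\end{equation}
Then $U(r\,\cdot,r^2\cdot)$ has the law of $\sigma(r)U$. With $\mathsf L=-\partial_u-\frac12\Delta$, the Cameron--Martin product of $U$ is
\[
\langle f,f'\rangle=\int u^{a/2}\,\mathsf Lf\;\mathsf Lf'\,dx\,du .
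\]
For $D$ relatively open in $\bbR^2\times[0,\infty)$, let $\cH_D$ be the closure of $C_c^\infty(D)$, and let $\psi_D$ be the corresponding projection of $U$. We use cylinders, the whole half-space (where $\psi_D=U$), and slabs $\{u<\ell^2\}$ over the plane or over a torus of side $\ell$. By uniqueness for the heat equation, a slab field is given by \eqref{U} restricted to $v<\ell^2$, with the periodized kernel on the torus.

Since the product is local, disjoint domains carry independent fields. For a cylinder $Z\subseteq D$ we have
\[
\psi_D=\psi_Z+\fh_Z,
\]
where the two terms are independent, and $\psi_Z$ vanishes outside $\overline Z$ and is determined by the field near $\overline Z$. For $Z=Z(x,r)$ and smooth $f$ we set
\[
O_Z(f)=\sigma(r)^{-1}\sup_{Z(x,9r/10)}\big(r|\nabla f|+r^2|\nabla^2f|+r^2|\partial_uf|\big).
\]

\begin{lem}\label{harm}
Let $Z=Z(x,r)\subseteq D$. Then $\fh_Z$ is smooth in $Z$ and $\bbP[O_Z(\fh_Z)>K]\le Ce^{-cK^2}$. The variance of $\fh_Z(x,0)$ is at most $C\sigma(r)^2/a$. It is at most $C\sigma(r)^2\log(2\ell/r)$ if $D$ lies in a slab of height $\ell^2$.
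\end{lem}

\begin{proof}
By scaling take $r=1$. Being a projection, $\fh_Z$ has against each test function a variance no larger than that of $U$, or of the slab field. For a fixed test function these variances are at most $C/a$ and $C\log(2\ell)$, and at most $C$ if the test function has integral zero.

Similarly $\Psi=u^{a/2}\mathsf L\fh_Z$, extended by zero to $u<0$, has bounded variances. Orthogonality to $\cH_Z$ says that $\partial_u\Psi=\frac12\Delta\Psi$ in $(x+(-1,1)^2)\times(-\infty,1)$. By interior regularity, $\Psi$ is smooth, vanishes to infinite order at $u=0$, and its derivatives have locally bounded variances. Thus $\fh_Z$ solves the backward heat equation $\mathsf L\fh_Z=u^{-a/2}\Psi$ with a smooth source. Interior regularity for this equation holds up to $u=0$, and it bounds the variances of all derivatives of $\fh_Z$. Sobolev embedding and Gaussian concentration give the claim.
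\end{proof}

For $f\in\cH_D$ and $G\ge0$, the Cameron--Martin formula reads
\begin{equation}\label{CM}
\bbE[G(\psi_D)]=\bbE\big[G(\psi_D+f)\,e^{-\langle f,\psi_D\rangle-\|f\|^2/2}\big].
\end{equation}
If $\chi$ is a fixed smooth cutoff rescaled to $Z(x,9r/10)$, then $\|\chi f\|\le CK$ whenever $O_Z(f)+|f(x,0)|/\sigma(r)\le K$. So for events depending on the field in $Z(x,4r/5)$, the probabilities $p,p'$ under $\psi_Z$ and $\psi_Z+f$ satisfy
\begin{equation}\label{transfer}
p\le C_K\sqrt{p'}\qquad\text{and}\qquad p'\le C_K\sqrt p .
\end{equation}

We now define the approximating fields. Fix $T\ge T_0$. From now on $U$ is driven by a noise which agrees with $W$ for $v>T$ and is independent of it for $v\le T$. Let $q$ be $g_T$ restricted to $Q(0,T)$ and normalized to mass one. Let $\eta_z$ be i.i.d.\ centered Gaussian variables of variance $1/T$. For $t\in[0,1]$ and $z\in\bbZ^2$ put
\[
w_z=w^t_z=\int q(y-z)U(y,T)\,dy+t\zeta_z+\eta_z,\qquad
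\zeta_z=\epsilon_z+\int_{v\le T,\ |y-z|_\infty\le T}\mathsf k(y-z,v)\,W(dy,dv).
\]
Set $\Phi_T(x)=\int_{v>T}v^{-a/4}g_v(x-y)W(dy,dv)$. By \eqref{kernel},
\begin{equation}\label{approx}
\varphi-w^1,\quad \Phi_T-w^0\quad\text{and}\quad\nabla\Phi_T\quad\text{are centered Gaussian with variances at most }C_*/T .
\end{equation}

We write $w[\psi]$ when $U$ is replaced by $\psi$, and often just refer to the field $\psi$. Adding a function to $U$ adds a local average of it to $w$, so signs and constants are preserved. The Gaussian variables that generate $\zeta$ and $\eta$ are called the \emph{local noise}. The variable $w_z$ is a $C_*$-Lipschitz function of the local noise within distance $T$ of $z$, and we take $T_0$ so that $C_*\le\log T$. Let $\cF_Z$ be generated by $\fh_Z$ and the local noise outside the base of $Z$. It contains all $w_z$ with $z$ farther than $T$ from that base.

\begin{lem}\label{multi}
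Let $Z_1\supseteq\dots\supseteq Z_{J+1}$ be cylinders in $D$ whose radii decrease by the factor $L$, each contained in the previous one shrunk by $9/10$. Add to $\psi_D$ a deterministic $f$ with $O_{Z_1}(f)\le O$, and put $O_j=O_{Z_j}(\fh_{Z_j}+f)$. Then
\begin{equation}\label{sumO}
\bbE\exp\Big(\sum_{j\le J}O_j\Big)\le e^{2O}C^J .
\end{equation}
Given $B,\theta>0$ there are $K_0,\varepsilon_0>0$ with the following property. If $E_j\in\cF_{Z_{j+1}}$ and $\bbP[E_j\,|\,\cF_{Z_j}]\le\varepsilon_0$ on $\{O_j\le K_0\}$, then at least $\theta J$ of the events $E_j$ occur with probability at most $2e^{2O-BJ}$.
\end{lem}

\begin{proof}
The increments $\fh_{Z_i}-\fh_{Z_{i-1}}$ (with $\fh_{Z_0}=0$) are independent, and Lemma~\ref{harm} applies to each of them. Moreover $O_{Z_j}(\cdot)\le L^{i-j}O_{Z_i}(\cdot)$ for $j\ge i$. This gives \eqref{sumO}. The probability that $O_j>K_0$ for $\theta J/2$ indices is therefore at most $e^{2O}C^Je^{-K_0\theta J/2}$. The probability that $E_j\cap\{O_j\le K_0\}$ occurs for $\theta J/2$ indices is at most $2^J\varepsilon_0^{\theta J/2}$.
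\end{proof}

At a level $h$, paint the unit square centered at $z$ black if $w_z\ge h$ and white otherwise. Then repaint white a small square around each corner. Black paths correspond to nearest-neighbor paths, and white paths to $*$-paths. The two colors are separated by disjoint simple curves, the \emph{interfaces}. Clusters are taken to be closed sets.

We use the theorem of K\"ohler-Schindler and Tassion \cite[Theorem 1]{KST}. It concerns positively associated bond percolation on $\bbZ^2$ that is invariant under the symmetries of the lattice. It bounds the probability of crossing a rectangle in the long direction from below by $\Upsilon(p)$, where $p$ is the probability of crossing it in the short direction. Here $\Upsilon$ is an increasing homeomorphism of $[0,1]$ depending only on the aspect ratio. For a slab field, $w$ is an increasing function of independent variables. So the theorem applies to the edges with two black endpoints and to their dual, and hence to both colors.

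\section{The critical window}\label{s3}

In this section we show that crossing probabilities at scale $r$ pass from near $1$ to near $0$ within a window of width $\sigma(r)$. The constants are uniform in $a$, which is essential later.

\begin{lem}\label{twoarm}
There is $\gamma\in(0,1)$ such that, for $D\supseteq Z(x,r)$ and $CT\le s\le r$, both colors cross $Q(x,r)\setminus Q(x,s)$ under $\psi_D$ with probability at most $C(s/r)^\gamma$.
\end{lem}

\begin{proof}
Take the slab field of height $\ell^2$, with $\ell\ge CT$. At any level, one of the two colors crosses a square with probability at least $1/2$. By \cite{KST} and positive association, $Q(x,\ell/2)\setminus Q(x,\ell/4)$ contains a monochromatic circuit with probability at least $c$. By Lemma~\ref{harm} and \eqref{transfer}, the same holds for $\psi_{Z(x,\ell)}+f$ with probability at least $c_K$ whenever $O_{Z(x,\ell)}(f)\le K$, since the value $f(x,0)$ only changes the level.

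Apply this to the $J\asymp\log(r/s)$ cylinders $Z(x,L^{-j}r)$ of radius larger than $Ls$. By \eqref{sumO}, for large $K$ at least half of them have $O_j\le K$, except with probability $e^{-J}$. Each of these gives a conditional chance $c_K$ to stop one of the colors.
\end{proof}

From now on $a\le\min(\gamma/2,1/200)$.

\begin{prop}\label{window}
For $r\ge T^2$ there is a level $h_r$ with the following property. For $\lambda\ge1$, $\varepsilon>0$ and any rectangle $R\subseteq(-\frac9{10}\lambda,\frac9{10}\lambda)^2$, there is $K$ such that with probability at least $1-\varepsilon$ under $\psi_{Z(0,\lambda r)}$, the rectangle $rR$ has a black long crossing at level $h_r-K\sigma(r)$ and a white long crossing at level $h_r+K\sigma(r)$.
\end{prop}

\begin{proof}
Consider the slab field over the torus of side $\ell=2^k\in[r,2r)$. Let $E$ be the event that there is a non-contractible black circuit, and let $P(h)$ be its probability at level $h$. We claim that
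\begin{equation}\label{diff}
-P'(h)\ge c\,P(h)(1-P(h))/\sigma(\ell).
\end{equation}

\emph{Blocks.} Fix $j_0$ with $2^{j_0}\asymp T$. The cylinders of generation $j\in[j_0,k)$ are those over the dyadic squares of side $2^j$, and the slab is the single one of generation $k$. To a cylinder $Z$ of generation $j>j_0$ attach the block ``$\psi_Z$ minus the fields of its four children''. To one of generation $j_0$ attach $\psi_Z$ and the local noise in its base. The blocks are independent and determine $w$.

Let $d_Z(z)$ be the Lipschitz constant of $w_z$ as a function of the block $Z$, for its Cameron--Martin norm. It vanishes unless $z$ is within distance $T$ of the base, and it is always at most $C\log\ell$. If $z$ is at distance $d\ge CT$ from the grid of generation $j-1$, then Lemma~\ref{harm} for $Z(z,d)$ gives $d_Z(z)\le C\sigma(d)\log(2^{j+1}/d)$. Hence the average over $z$ of $\sum_Zd_Z(z)$, summed over generation $j$, is at most
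\[
m_j=C\sigma(2^j)+CT2^{-j}\log\ell .
\]

\emph{Influences.} Let $I_Z$ be the probability that resampling the block $Z$ changes $\one_E$. Moving this block by a vector of norm $u$ changes $w_z$ by at most $u\,d_Z(z)$. Gaussian isoperimetry, conditionally on the other blocks, therefore gives
\[
I_Z\le C\,\partial_u\bbP[w+u\,d_Z\in E]\big|_{u=0}.
\]
By translation invariance, the derivative of $\bbP[E]$ under a shift at any single site is $-P'(h)/\ell^2$. So the influences of generation $j$ sum to at most $-Cm_jP'(h)$.

\emph{Exploration.} Reveal the colors along a uniformly chosen horizontal loop and vertical loop, and follow all interfaces that meet them. This determines $E$. A block of generation $j$ is queried only if it is within distance $C2^j$ of the loops, or joined to them by an interface starting within distance $C2^j$ of it. By Lemma~\ref{twoarm} this has probability at most $C(2^j/\ell)^\gamma$.

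The inequality of \cite{OSSS} bounds the variance of $\one_E$ by the sum over the blocks of the query probability times $I_Z$. Since $a\le\gamma/2$ and $\ell\ge T^2$,
\[
\sum_j(2^j/\ell)^\gamma m_j\le C\sigma(\ell)+C(T/\ell)^\gamma\log\ell\le C\sigma(\ell),
\]
and \eqref{diff} follows.

Define $h_r$ by $P(h_r)=1/2$. At level $h_r-K\sigma(r)$, the event $E$ has probability at least $1-e^{-cK}$. For any fixed $\delta$, it forces one of $C_\delta$ congruent $\delta\ell\times2\delta\ell$ rectangles to have a black short crossing. By positive association, each of them then has one with probability close to $1$. By Lemma~\ref{harm}, the torus field, the planar slab field and $\psi_{Z(0,\lambda r)}$ can be coupled locally with differences of order $\sigma(r)$. Applying \cite{KST} to the planar slab field and gluing gives the black crossing of $rR$. The complement of $E$ forces a non-contractible white circuit, so the white case is identical.
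\end{proof}

\begin{cor}\label{crit}
There is a level $h_*=h_*(T,t)$ such that the following hold for $w=w[U]$.
\begin{enumerate}
\item For each rectangle $R$ and $\varepsilon>0$ there is $K=K(R,\varepsilon,a)$ such that for $r\ge T^2$, with probability at least $1-\varepsilon$, $rR$ has a black long crossing at level $h_*-K\sigma(r)$ and a white one at level $h_*+K\sigma(r)$.
\item For $R_0=[-\frac12,\frac12]\times[-\frac16,\frac16]$ and $r\ge T^4$, these crossings of $rR_0$ exist at the levels $h_*\mp C_*\sigma(\sqrt r)$ with probability at least $1-Cr^{-c}$.
\end{enumerate}
\end{cor}

\begin{proof}
Let $r\ge T^2$ and $r_n=L^nr$. Let $\pi_n$ be the probability under $\psi_{Z(0,r_n)}$ that $r_nR_0$ has no black long crossing at level $h_r-K\sum_{i\le n}(i+1)\sigma(r_i)$. If $r_{n+1}R_0$ is not crossed, then among $C$ copies of $r_nR_0$ there are two, lying in distant cylinders, which are not crossed. By Lemma~\ref{harm},
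\[
\pi_{n+1}\le C\pi_n^2+Ce^{-cK^2(n+1)^2}.
\]
For large $K$, Proposition~\ref{window} starts an induction which gives $\pi_n\le c2^{-n}$.

All these levels exceed $h_r-C_*\sigma(r)$. By Lemma~\ref{harm} and gluing, after increasing $C_*$, the field $U$ has black long crossings at this level with probability at least $1-C2^{-n}$ at all scales in $[r_n,r_{n+1}]$. The same holds for white at level $h_r+C_*\sigma(r)$. Transversal crossings of different colors exclude each other, so $|h_r-h_{r'}|\le C_*(\sigma(r)+\sigma(r'))$. Let $h_*=\lim h_r$. Now (1) follows from Proposition~\ref{window} and Lemma~\ref{harm}. Part (2) follows by starting the induction at scale $\sqrt r$.
\end{proof}

\begin{prop}\label{level}
The level $\alpha_*$ is finite, and $|h_*(T,1)-\alpha_*|+|h_*(T,0)|\le C_*T^{-1/3}$.
\end{prop}

\begin{proof}
Take $r=T^{1/a}$, so that $\sigma(r)=T^{-1/2}$. With high probability the fields in \eqref{approx} are bounded by $T^{-1/3}$ on $Q(0,r)$, both for $T$ and for a given $T'\in[T,T^2]$. Corollary~\ref{crit}(1) then gives $|h_*(T,1)-h_*(T',1)|\le C_*T^{-1/3}$. Hence $h_*(T,1)$ converges at this rate to some $\alpha_\circ$.

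Let $\alpha<\alpha_\circ$. By Corollary~\ref{crit}(2) with $T=r^{1/4}$, the set $E^{\ge\alpha}$ crosses $rR_0$ with probability $1-O(r^{-c})$, and likewise for the rotated rectangle. Borel--Cantelli along $r=2^n$ gives an infinite cluster. For $\alpha>\alpha_\circ$ we get infinitely many white circuits in the same way. So $\alpha_\circ=\alpha_*$.

Finally, $w^0$ and $-w^0$ have the same law. In $Q(0,r)$, with high probability, every $*$-path can be completed to a nearest-neighbor path at a cost $CT^{-1/3}$ in the level. So if $|h_*(T,0)|>C_*T^{-1/3}$, a square would with high probability have a positive horizontal crossing and a negative vertical one. This is impossible.
\end{proof}

\section{Separation of interfaces}\label{s4}

In this section we show that the interfaces crossing an annulus end far from each other, and that they can then be steered by a Cameron--Martin shift. We fix $x$ and $r$, and write $Q_\rho=Q(x,\rho r)$. The field is $\psi_D$ with $D\supseteq Z(x,5r)$, and the level is arbitrary. A \emph{crossing cluster} of an annulus is a monochromatic component of it which meets both boundary components.

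Let $2\le\rho_0<\rho_1<\rho_2\le3$ and $V=Q_4\setminus Q_{\rho_0}$. Let $\mathsf N_0$ be the number of crossing clusters of $Q_4\setminus Q_{7/2}$. Let $\mathsf M_\delta(\rho)$ be the number of crossing clusters of $V$ that have a point on $\partial Q_\rho$ within distance $\delta r$ of another crossing cluster of the same color.

\begin{lem}\label{akn}
Let $Z=Z(x,3.4r)$ and $O=O_Z(\fh_Z)$. For $\varepsilon>0$ there is $J_0=J_0(\varepsilon,\rho_0,\rho_1,\rho_2)$ such that, with $\delta=L^{-J_0-\lceil O\rceil}$,
\[
\bbE\Big[\int_{\rho_1}^{\rho_2}\mathsf M_\delta(\rho)\,d\rho\,\Big|\,\cF_Z\Big]\le\varepsilon\,\mathsf N_0\qquad\text{on }\{\delta r\ge T^2\}.
\]
\end{lem}

\begin{proof}
We condition on $\cF_Z$, which fixes $\mathsf N_0$ and $O$. Take $j_0$ with $L^{-j_0}$ much smaller than $\rho_1-\rho_0$, and put $J=J_0+\lceil O\rceil-j_0$. For $j_0<j\le j_0+J$, consider the cells $b=Q(y,s)$, $s=L^{-j}r$, of nested grids that meet $Q_{\rho_2}\setminus Q_{\rho_1}$.

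Call $b$ \emph{regular} if, for some $h$, the annulus $Q(y,4s)\setminus Q(y,2s)$ has a black circuit at level $h-K\sigma(s)$ and a white circuit at level $h+K\sigma(s)$. This property is unaffected by adding constants. By Proposition~\ref{window}, Lemma~\ref{multi} applies to the cylinders $Z(y,1000s)$ with any $B$, once $K$ is large. Take a union bound over the $CL^{2(j_0+J)}$ smallest cells. For an absolute $K$ and large $J_0$ we find that, outside an event of probability $\varepsilon/2$, at least half of the cells containing any given point are regular.

Let $f_b$ be a smooth non-negative bump, equal to $2K\sigma(s)$ on $Z(y,5s)$ and supported in $Z(y,6s)$. Let $n_b$ be the number of black crossing clusters of $V$ that meet $Q(y,2s)$. Let $\mathsf F\le\mathsf N_0$ be the number of black clusters of $V$ that meet both $\partial Q_4$ and $Q_{7/2}$. It can only decrease when the field is raised inside $Z$.

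Suppose that $b$ is regular and $n_b\ge1$. Then there is no white circuit around $b$ at the current level, so adding $f_b$ creates a black one. Hence
\begin{equation}\label{merge}
\mathsf F(\psi)-\mathsf F(\psi+f_b)\ge(n_b-1)_+\one\{b\text{ regular}\}.
\end{equation}

Put $Y_b=\exp(\langle f_b,\psi_Z\rangle-\|f_b\|^2/2)-1$ and $Y=\sum_jL^{-j}\sum_{b\text{ of generation }j}Y_b$. We have $\bbE[Y_bY_{b'}]=e^{\langle f_b,f_{b'}\rangle}-1$. For generations $j\le j'$, each $b'$ has support meeting that of at most $C$ cells $b$, and then $|\langle f_b,f_{b'}\rangle|\le CL^{-2(j'-j)}$. Therefore
\[
\bbE[Y^2]\le C\sum_{j\le j'}L^{j-j'}\le CJ .
\]
By \eqref{CM} and \eqref{merge},
\begin{equation}\label{bessel}
\sum_jL^{-j}\sum_b\bbE\big[(n_b-1)_+\one\{b\text{ regular}\}\big]\le-\bbE[\mathsf F\,Y]\le C\mathsf N_0\sqrt J .
\end{equation}

Outside the exceptional event, each black cluster counted by $\mathsf M_\delta(\rho)$ is counted by $n_b$ for at least $J/2$ regular cells $b$ that meet $\partial Q_\rho$ and have $n_b\ge2$. A cell of generation $j$ meets $\partial Q_\rho$ for a set of $\rho$ of length at most $2L^{-j}$. So by \eqref{bessel} these clusters contribute at most $C\mathsf N_0/\sqrt J$ to the expected integral. White clusters are treated with $-f_b$. On the exceptional event we use $\mathsf M_\delta\le\mathsf N_0$.
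\end{proof}

\begin{lem}\label{count}
For $r\ge T^4$, the expected number of crossing clusters of $Q_4\setminus Q_2$ is at most $C$.
\end{lem}

\begin{proof}
Call this number $\mathsf N$, and let $n(r)$ be the supremum of $\bbE[\mathsf N]$ over $x$, $D$ and the level. We have $\mathsf N\le Cr$, and $\mathsf N\le\mathsf M_\delta(\rho)+C/\delta$ for every $\rho$. Covering $\partial Q_{15/4}$ by small annuli gives $\bbE[\mathsf N_0]\le Cn(r/100)$.

By Lemma~\ref{harm}, $\bbE[1/\delta]\le C_\varepsilon$, and for $r\ge T^3$ the event $\delta r<T^2$ has probability at most $1/r$. So Lemma~\ref{akn} with small $\varepsilon$ gives $n(r)\le100^{-4}n(r/100)+C$ for $r\ge T^3$. Iterating, $n(r)\le C+CT^3(T^3/r)^4$.
\end{proof}

Let $\mathsf I(\rho)$ be the number of interface arcs that cross $Q_4\setminus Q_\rho$. It is non-decreasing in $\rho$. When it is positive, these arcs alternate with the crossing clusters. The \emph{tip} of an arc is its endpoint on $\partial Q_\rho$. We call the coloring \emph{$\delta$-separated with radius $\rho\in[2,3]$} if $\mathsf I(\rho)=\mathsf I(\rho+\delta)$ and, in case $\mathsf I(\rho)\ge4$, each tip is at distance at least $\delta r$ from all the other arcs.

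\begin{lem}\label{sep}
For $\varepsilon>0$ there is $\delta>0$ such that, for $r\ge T^4$, the coloring is $\delta$-separated with probability at least $1-\varepsilon$.
\end{lem}

\begin{proof}
By Lemma~\ref{count} and a covering, $\mathsf I(3)$ and $\mathsf N_0$ have bounded expectations. Cut $[2,3]$ into $n$ equal intervals. On one of them, $[\rho_0,\rho_3]$, the function $\mathsf I$ is constant with probability at least $1-C/n$. Apply Lemma~\ref{akn} to its middle third. As $O$ is tight, for small $\delta$ there is with high probability a $\rho$ in this third with $\mathsf M_\delta(\rho)=0$.

On these two events, the arcs crossing $Q_4\setminus Q_\rho$ are initial segments of the arcs crossing $V$. If there are at least four of them, any two border distinct clusters of some color. So a tip closer than $\delta r$ to another arc would contribute to $\mathsf M_\delta(\rho)$.
\end{proof}

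The next lemma is deterministic. Let $\Gamma_1=\{|x_2|\le-x_1/2\}$, and let $\Gamma_2,\Gamma_3,\Gamma_4$ be its successive clockwise quarter turns, all recentered at $x$. The \emph{color of $i$} is black for odd $i$ and white for even $i$.

\begin{lem}\label{surgery}
For $\delta>0$ there are finitely many smooth functions $F:\bbR^2\to[-1,1]$, called patterns, and finitely many rectangles in $Q_4\setminus Q_{1/10}$, all defined at unit scale and dilated by $r$, such that the following holds for $r\ge T^4$.

Let the coloring be $\delta$-separated with radius $\rho$, and let $C_1\ne C_3$ be black crossing clusters of $Q_4\setminus Q_{\rho+\delta}$. We can choose a pattern $F$ that vanishes on $Q_{1/10}$ and outside $Q_{\rho+\delta/2}$, and that satisfies $(-1)^{i+1}F\ge0$ near $\Gamma_i\cap Q_1$. Add a non-negative multiple of $F$ to $U(\cdot,T)$, and change $w$ arbitrarily in $Q_1$. Suppose that every rectangle near which $F=1$ (resp.\ $F=-1$) now has a black (resp.\ white) long crossing. Then there are connected sets $\cN_i\subseteq Q_4$, of the color of $i$, such that:
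\begin{enumerate}
\item $\cN_i$ contains a transversal crossing of $\Gamma_i\cap(Q_{1/6}\setminus Q_{1/8})$;
\item $C_1\subseteq\cN_1$ and $C_3\subseteq\cN_3$;
\item the white crossing clusters of $Q_4\setminus Q_{\rho+\delta}$ lying clockwise from $C_1$ to $C_3$ are in $\cN_2$, and the others are in $\cN_4$. Those in the same $\cN_i$ are joined by white paths avoiding $Q_1$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $\mathsf I(\rho)=\mathsf I(\rho+\delta)$, the crossing clusters of the two annuli correspond bijectively. To each cluster of $Q_4\setminus Q_\rho$ assign the arc on its clockwise side, and an arm in the cluster running along that arc to its tip. This arm stays away from all the other tips.

Draw four disjoint connected corridors in the union of the interior of $Q_\rho$ and the discs of radius $\delta r/10$ around the tips. The first and third contain the discs of $C_1$ and $C_3$. The second and fourth contain the discs of the two groups of white clusters, and are connected outside $Q_1$. Inside $Q_1$, corridor $i$ is a neighborhood of $\Gamma_i\setminus Q_{1/9}$. This is possible because the cyclic orders agree.

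Let $F=(-1)^{i+1}$ on corridor $i$, with that sign on a thin neighborhood of it, and $F=0$ elsewhere. Choose rectangles whose long crossings form a connected set along each corridor, with a circuit around each of its tips and the crossing in (1). Each assigned arm that we use sees only a shift of its own sign. So it survives, and it meets the circuit around its tip. This gives the sets $\cN_i$.

At unit scale, the same pattern and rectangles serve for nearby radii and tips. The $\delta$-separated arrangements form a compact set, so finitely many choices suffice.
\end{proof}

\section{Mixing at the pivotal site}\label{s5}

Define the crossing level
\[
H=H^t_N=\max_{\pi:A_N\to S_N}\ \min_{z\in\pi}w^t_z ,
\]
where $\pi$ ranges over nearest-neighbor paths. Let $X$ be the a.s.\ unique site with $w^t_X=H$. The map $t\mapsto H^t_N$ is piecewise linear, with derivative $\zeta_X$. The aim of this section is the following estimate.

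\begin{prop}\label{mixing}
There are $c_1>0$ and a bounded measurable function $\mu=\mu_T:[0,1]\to\bbR$ such that for $N\ge T^{20}$,
\[
\bbE\big|\bbE[\zeta_X\,|\,H]-\mu(t)\big|\le C_*N^{-c_1}.
\]
\end{prop}

We first show that $X$ is far from $A_N$ and $S_N$.

\begin{lem}\label{far}
Let $n=2000\sqrt N$ and $N\ge T^{20}$. Then $X$ is within distance $n$ of $A_N\cup S_N$ with probability at most $C_*N^{-1/10}$.
\end{lem}

\begin{proof}
Let $H'\ge H$ be the crossing level between the $4n$-neighborhoods of $A_N$ and $S_N$. We claim that $\bbP[H<h\le H']\le C_*n/N$ for every $h$. We average over translations of $(A_N,S_N)$ by $v\in\bbZ^2$ with $|v|\le N$. For each $v$, the event forces a black cluster of $Q(0,C_*N)$, of diameter at least $N/C_*$, to come within distance $4n$ of one of the translated sets without meeting it. By Lemma~\ref{count}, the expected number of clusters with such a diameter is at most $C_*$.

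Fix one such cluster. Since the boundaries are Lipschitz, there are finitely many $e\in\bbZ^2$ with the following property. If the cluster narrowly misses $A_N+v$, then for one of these $e$ it meets $A_N+v+je$ for all $j\in[C_*n,N/C_*]$. So the narrow misses have density at most $C_*n/N$ along lines of direction $e$. The same holds for $S_N$, and the claim follows. Integrating over $h$ gives $\bbE[H'-H]\le C_*N^{-1/2}\log N$.

Let $f\ge0$ be a smooth function equal to $1$ over the $2n$-neighborhood of $\partial(NA)\cup\partial(NS)$ for $u\le n^2$, and supported over the $3n$-neighborhood. We can arrange that $\|f\|^2\le C_*(N/n)n^a$. Adding a multiple of $f$ does not change $H'$. It moves $H$ at a non-negative rate, which equals $1$ when $X$ is near the two sets. Differentiating \eqref{CM} for a primitive of a smooth $\phi\ge0$, evaluated at $H-H'$, gives
\[
\bbE[\phi(H-H');\ X\text{ near}]\le\|f\|\textstyle\int\phi .
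\]
Thus $\bbP[X\text{ near}]\le2\beta\|f\|+\bbE[H'-H]/\beta$ for all $\beta>0$. Take $\beta=N^{-3/8}$.
\end{proof}

\subsection*{Pivotal measures} We write $\bbE[\delta(w_z)G]$ for the density of $w_z$ at $0$ times $\bbE[G\,|\,w_z=0]$. It is computed by integrating over $\eta_z$. Consider a connection event at level $0$. Russo's formula says that its derivative under the shift $U+uf$ is
\[
\sum_z\bar f(z)\,\bbE[\delta(w_z)\one\{z\text{ pivotal}\}],
\]
where $\bar f(z)$ is the effect of $f$ on $w_z$. By \eqref{CM} this derivative is at most $\|f\|$. Apply this conditionally on $\cF_Z$, for $Z=Z(y,s)$, $s\ge CT$, and a bump of height $\sigma(s)$. We obtain, for every event $\mathcal B\in\cF_Z$ and after any deterministic shift of the field,
\begin{equation}\label{density}
\sigma(s)\sum_{z\in Q(y,3s/4)}\bbE\big[\delta(w_z)\one\{z\text{ pivotal}\}\one_{\mathcal B}\big]\le C\,\bbP[\mathcal B].
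\end{equation}

The cells of generation $j$ are the squares $y+[-r,r)^2$, with $r=L^j$ and $y\in r(2\bbZ+1)^2$. Let $b_j$ be the cell containing $X$, let $y$ be its center, and put $Z_j=Z(y,1000r)$. Let $\cG_j$ be generated by $H$, $b_j$ and $\cF_{Z_j}$. These $\sigma$-algebras increase as $j$ decreases.

Suppose that $Q(y,1002r)$ avoids $A_N\cup S_N$. The \emph{state} $\bs_j$ consists of the following data, recentered at $y$:
\begin{itemize}
\item the restrictions to $Z(y,1001r)$ of $\fh_{Z_j}-H$ and of the local noise in $\cF_{Z_j}$;
\item the connections made at level $H$ outside $Q(y,1000r+2T)$ among the sites adjacent to this square and the two sets $A_N,S_N$. We do not distinguish these two sets from each other.
\end{itemize}
Given a state $\bs$, let $\bbP_\bs$ be the law under which $\psi_{Z_j}$ and the remaining local noise are sampled afresh. The level is now $0$. Define
\[
\Lambda_\bs(G)=\sigma(r)\sum_{z\in b_j}\bbE_\bs\big[\delta(w_z)\one\{z\text{ pivotal}\}\,G\big].
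\]
The event $\{H=h,X=z\}$ means that $w_z=h$ and $z$ is pivotal at level $h$. Hence, given $\cG_j$, the inner variables and $X$ have law $\Lambda_{\bs_j}/\Lambda_{\bs_j}(1)$. In particular $\bs_j,\bs_{j-1},\dots$ is a Markov chain. Its transitions, and the law of $\zeta_X$ given $\bs_j$, do not depend on $N$.

\subsection*{A reference configuration} Fix $r=L^j\ge T^4$ and a center $y$. Write $\sigma=\sigma(r)$, $Q_\rho=Q(y,\rho r)$, $Z=Z(y,1000r)$ and $M=Z(y,40r)$. We extend spatial functions to space-time by a fixed cutoff in $u/r^2$, equal to $1$ on $[0,1]$.

Let $\mathcal J$ be the event that both of the following hold at level $0$:
\begin{enumerate}
\item[(J1)] $Q_4\setminus Q_1$ has exactly two black crossing clusters;
\item[(J2)] for each $i$, a path of the color of $i$ joins $\partial Q_9$ to $Q_1$ within $\Gamma_i\cup Q_4$.
\end{enumerate}
On $\mathcal J$, call $z$ \emph{locally pivotal} if it is pivotal for the connection within $Q_4$ of these two clusters. For the field $\psi_M-h_r$ define the measure
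\[
\nu(G)=\sigma\sum_{z\in Q_{0.6}}\bbE\big[\delta(w_z)\one_{\mathcal J}\one\{z\text{ locally pivotal}\}\,G\big].
\]

\begin{lem}\label{gadget}
$\nu(1)\ge c$.
\end{lem}

\begin{proof}
Add to the field a smooth function equal to $(-1)^{i+1}K\sigma$ on $\Gamma_i\cap(Q_{9.5}\setminus Q_{1.5})$. Choose $K$, then $\delta$, then $K'$. By Proposition~\ref{window}, Lemma~\ref{sep} and \eqref{CM}, the following three properties hold together with probability at least $1/2$.
\begin{itemize}
\item For each $i$, a path of the color of $i$ joins $\partial Q_9$ to $Q_2$ within $\Gamma_i$.
\item The coloring is $\delta$-separated.
\item The rectangles of Lemma~\ref{surgery} have black long crossings at level $-K'\sigma$ and white ones at level $K'\sigma$, and $Q_{1/3}\setminus Q_{1/4}$ has circuits of these colors at these levels.
\end{itemize}
Let $C_1,C_3$ be the clusters of $Q_4\setminus Q_{\rho+\delta}$ in which the two black paths first reach $Q_{\rho+\delta}$. They are distinct because of the white paths. With probability at least $c$, Lemma~\ref{surgery} selects one fixed pattern $F$. We add $K'\sigma F$.

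The four paths continue through the sets $\cN_i$, so (J2) holds. Every black crossing cluster of $Q_4\setminus Q_1$ contains one of $Q_4\setminus Q_{\rho+\delta}$. If the latter is neither $C_1$ nor $C_3$, then by property (3) a white path avoiding $Q_1$ separates it from $C_1$, and hence from $Q_1$. The sets $\cN_2,\cN_4$ keep $C_1$ and $C_3$ apart in $Q_4\setminus Q_1$. So (J1) holds.

Now add $u\sigma$ times a bump which equals $1$ on $Q_{0.4}$ and is supported in $Q_{1/2}$. This does not affect $\mathcal J$. For $u=2K'$ a black circuit joins $\cN_1$ to $\cN_3$. For $u=-2K'$ a white circuit joins $\cN_2$ to $\cN_4$. By Russo's formula there is a value of $u$ for which the total shift $f$ satisfies $\nu_f(1)\ge c$. Here $\nu_f$ denotes $\nu$ for the shifted field, and $\|f\|\le C$. By \eqref{CM}, Cauchy--Schwarz and \eqref{density},
\[
\nu_f(1)^2\le e^{\|f\|^2}\nu(1)\,\nu_{2f}(1)\le C\nu(1).\qedhere
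\]
\end{proof}

\subsection*{Good states} We now use Lemma~\ref{surgery} at scale $50r$, so that the interfaces lie in $Q_{200}\setminus Q_{100}$. Let $f_F$ be $\sigma$ times the pattern $F$ at this scale. It vanishes over $Q_5$. The level is $0$, and $\fh_M$ includes the constant subtracted from the field.

Let $\cR$ be the event that $|\langle f_F,\psi_Z\rangle|\le K_2$ for all patterns, and that all rectangles of the lemma have a black long crossing at level $-K_2\sigma$ and a white one at level $K_2\sigma$. Let $\cE_j\in\cF_M$ be the event that either $Q_{200}\setminus Q_{100}$ contains a monochromatic circuit, or all of the following hold:
\begin{enumerate}
\item[(E1)] the coloring is $\delta$-separated at scale $50r$;
\item[(E2)] $O_M(\fh_M)+|\fh_M(y,0)+h_r|/\sigma\le K_1$;
\item[(E3)] $\bbP[\cR\,|\,\cF_M]\ge1-\varepsilon_1$.
\end{enumerate}
Given $K_0,\varepsilon_0$ and $\varepsilon_1$, we can choose $\delta,K_1,K_2$ so that
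\begin{equation}\label{Egood}
\bbP[\cE_j^c\,|\,\cF_Z]\le\varepsilon_0\qquad\text{on }\{O_Z(\fh_Z)\le K_0\}.
\end{equation}
Indeed, if $|\fh_Z(y,0)+h_r|/\sigma$ exceeds a large constant, Proposition~\ref{window} provides the circuit. Otherwise (E1) follows from Lemma~\ref{sep} and \eqref{transfer}, (E2) from Lemma~\ref{harm}, and (E3) from Proposition~\ref{window} and Markov's inequality.

We call a state \emph{good} if $\Lambda_\bs(\cE_j)\ge\Lambda_\bs(1)/2$.

\begin{lem}\label{doeblin}
Let $\varepsilon_1$ be a small enough absolute constant. For any two good states of generation $j$, the two laws of $\bs_{j-1}$ have a common part of mass at least $c(\delta,K_1,K_2)>0$.
\end{lem}

\begin{proof}
Fix a good state $\bs$. If a site of $b_j$ is pivotal, there is no monochromatic circuit in $Q_{200}\setminus Q_{100}$. If $\cE_j$ also holds, then (E1)--(E3) hold. Write $Q^*=Q_{50(\rho+\delta)}$, where $\rho$ is the radius in (E1). Then $A_N$ and $S_N$ are not connected outside $Q^*$, and they are connected outside $Q^*$ to distinct black crossing clusters $C_1$ and $C_3$ of $Q_{200}\setminus Q^*$. Let $\cO_F\in\cF_M$ be the event that all these properties hold and Lemma~\ref{surgery} selects $F$. By \eqref{density} there is a pattern with
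\begin{equation}\label{upper}
\Lambda_\bs(1)\le2\Lambda_\bs(\cE_j)\le C\,\bbP_\bs[\cO_F].
\end{equation}

\emph{The shift.} Let $\chi$ be a cutoff equal to $1$ on $Z(y,10r)$ and supported in $Z(y,20r)$. Put $f'=-\chi(\fh_M+h_r)$. On $\cO_F$ we have $\|f'\|\le C$. Consider the shift $K_3f_F+f'$, with $K_3=K_2+CK_1$. The shifted field equals $\psi_M-h_r+K_3f_F$ on $Z(y,10r)$, and it equals $\psi_M-h_r$ on $Z(y,5r)$.

Let $\cR'=\cR\cap\{|\langle f',\psi_M\rangle|\le K_4\}$, where $K_4$ is such that $\bbP[\cR'\,|\,\cF_M]\ge1-2\varepsilon_1$ on $\cO_F$. Both $f_F$ and $f'$ are orthogonal to $\cH_{Z(y,4r)}$, so $\cR'\in\cF_{Z(y,0.9r)}$. Given $\cF_M$, we may view $\cR'$ as an event for $\psi_M$ and the local noise. By \eqref{density} and Lemma~\ref{gadget}, on $\cO_F$ we have
\begin{equation}\label{loss}
\nu(\cR'^c)\le C\varepsilon_1\le\nu(1)/3 .
\end{equation}

\emph{Local pivotality becomes global.} Suppose that $\cO_F\cap\cR'$ occurs, that $\psi_M-h_r$ satisfies $\mathcal J$, and that $z\in Q_{0.6}$ is locally pivotal. We claim that $z$ is pivotal for the shifted field. Lemma~\ref{surgery} applies to that field. The paths of (J2) survive, by the sign condition on $F$, and path $i$ meets $\cN_i$. So when $z$ is black, $A_N$ is connected to $S_N$.

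When $z$ is white, the two black clusters in (J1) are not connected in $Q_4$, so the two white crossing clusters are. Then $\cN_2$ and $\cN_4$ are connected, and hence all white crossing clusters of $Q_{200}\setminus Q^*$ are connected within $Q_{200}$. So no two black ones are. Any black path from $A_N$ to $S_N$ could therefore be rerouted to avoid $Q^*$. The coloring is unchanged there, so this contradicts $\cO_F$. The claim follows.

\emph{The next state.} The square used to define $\bs_{j-1}$ lies in $Q_{0.9}$. By (J1), a black path from this square to $\partial Q_4$ passes through one of two clusters. Outside the square these are not connected to each other, and they are connected to $A_N$ and $S_N$ in some order. So the connections recorded in $\bs_{j-1}$ can be read from the coloring of $Q_4$. By locality, the other data in $\bs_{j-1}$ are those of $\psi_M-h_r$ and the local noise. Thus $\bs_{j-1}$ is a function $\Pi$ of $\psi_M$, the local noise and $z$, and $\Pi$ does not depend on $\bs$.

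Apply \eqref{CM} first to $K_3f_F$ and then, conditionally on $\cF_M$, to $f'$. On $\cO_F\cap\cR'$ the resulting density is at least $c$. Hence for every set $\mathcal B$ of states,
\[
\Lambda_\bs(\bs_{j-1}\in\mathcal B)\ge c\,\bbE_\bs\big[\one_{\cO_F}\,\nu(\cR'\cap\{\Pi\in\mathcal B\})\big].
\]
By \eqref{upper} and \eqref{loss}, the law of $\bs_{j-1}$ dominates $c\,\Pi_*\nu_\bs$, for a measure $\nu_\bs\le\nu$ of mass at least $\frac23\nu(1)$. Any two such measures have a common part of mass at least $\nu(1)/3$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{mixing}]
Let $N\le N'\le N^2$, and take independent copies of the model for these two sizes. Consider the $J\asymp\log N$ generations $j_0<j\le j_1$, where $L^{j_0}$ and $L^{j_1}$ are the extreme powers of $L$ in $[N^{1/5},N^{1/2}]$. By Lemma~\ref{far}, all states are defined in both copies, except with probability $C_*N^{-1/10}$.

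\emph{Most states are good.} We bound the probability that $\cE_j$, taken at the cell $b_j$ and the level $H$, fails for at least $J/100$ generations. Up to a negligible event, $|H|\le N$. We sum over the $C_*N^4$ possible cells $b_{j_0}$, integrate over the level, and use \eqref{density} in $Z_{j_0}$. This bounds the probability by $C_*N^6$ times the largest probability of the same event for a fixed cell and a fixed level. By \eqref{Egood} and Lemma~\ref{multi}, the latter is at most $2e^{-BJ}$. We fix an absolute $B$ that makes the product at most $C_*/N$. This determines $K_0$ and $\varepsilon_0$, and then $\delta,K_1,K_2$.

If $\bs_j$ is not good, then $\cE_j\in\cG_{j-1}$ fails with conditional probability at least $1/2$. By Azuma's inequality, each copy has fewer than $J/4$ states that are not good, except with probability $C_*N^{-c}$.

\emph{Coupling.} Start from the independent $\sigma$-algebras $\cG_{j_1}$ and $\cG'_{j_1}$. Whenever both states are good, couple the next ones by Lemma~\ref{doeblin}. Once the states agree, let the two copies evolve identically. With probability at least $1-C_*N^{-c}$, either they have agreed or there were at least $J/2$ attempts. Each attempt succeeds with conditional probability at least $c$. Hence $\zeta_X=\zeta'_{X'}$ except with probability $C_*N^{-c}$.

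Both variables have $L^2$-norm at most $C_*\log N$. So for an absolute $c_1>0$,
\[
\bbE\big|\bbE[\zeta_X\,|\,\cG_{j_1}]-\bbE[\zeta'_{X'}\,|\,\cG'_{j_1}]\big|\le C_*N^{-c_1}.
\]
In particular $|\bbE[\zeta_X]-\bbE[\zeta'_{X'}]|\le C_*N^{-c_1}$. Summing along $N,N^2,N^4,\dots$, we see that $\bbE[\zeta_X]$ converges at this rate to a limit $\mu(t)$, uniformly in $t$. Averaging the last display over the second copy gives the proposition, since $H$ is $\cG_{j_1}$-measurable.
\end{proof}

\section{Proofs of the main results}\label{s6}

We now remove the short-range part of the field and compare what remains at different scales. Set $a_0=\min(\gamma/2,c_1,1/200)$. For real random variables, let $\mathrm d(Y,Y')$ be the supremum of $|\bbE[G(Y)]-\bbE[G(Y')]|$ over $G\in C^1$ with $|G|,|G'|\le1$.

\begin{proof}[Proof of Theorem~\ref{main}]
\textbf{Step 1: Interpolation.} Put $\kappa(t)=\int_0^t\mu$. For $N\ge T^{20}$ and a.e.\ $t$,
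\[
\frac{d}{dt}\,\bbE\big[G\big(N^{a/2}(H_N^t-\kappa(t))\big)\big]=N^{a/2}\,\bbE\big[G'\big(N^{a/2}(H_N^t-\kappa(t))\big)(\zeta_X-\mu(t))\big].
\]
By Proposition~\ref{mixing},
\begin{equation}\label{interp}
\mathrm d\big(N^{a/2}(H_N^1-\kappa(1)),\,N^{a/2}H_N^0\big)\le C_*N^{a/2-c_1}\le C_*N^{-c_1/2}.
\end{equation}
Finitely many black crossings connect $NA$ to $NS$, and finitely many white ones separate them. So by Corollary~\ref{crit}(1), the variables $N^{a/2}(H_N^t-h_*(T,t))$ are tight, uniformly in $T$ and $t$. Letting $N\to\infty$ in \eqref{interp} with $T$ fixed gives $\kappa(1)=h_*(T,1)-h_*(T,0)$. By Proposition~\ref{level}, $|\kappa(1)-\alpha_*|\le C_*T^{-1/3}$.

\textbf{Step 2: Passage to the continuum.} Let $H_N^\varphi$ be the crossing level of $\varphi$, so that $\cD^\alpha_N=\{H_N^\varphi<\alpha\}$. Let $\mathbf H_T(N)$ be the crossing level from $NA$ to $NS$ for the smooth field $\Phi_T$, along continuous paths. Let $T\in[N^{1/40},N^{1/20}]$. By \eqref{approx}, except with probability $C_*/N$,
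\[
|H^\varphi_N-H^1_N|+|H^0_N-\mathbf H_T(N)|\le T^{-1/3}.
\]
By scaling, $N^{a/2}\mathbf H_T(N)$ has the law of $Y_n=n^{a/2}\mathbf H_1(n)$, where $n=N/\sqrt T$. Since $N^{a/2}T^{-1/3}\le N^{1/400-1/120}$, we conclude from Step 1 that
\begin{equation}\label{hub}
\mathrm d\big(N^{a/2}(H_N^\varphi-\alpha_*),\,Y_n\big)\le C_*N^{-c}\qquad\text{for all }n\in[N^{39/40},N^{79/80}].
\end{equation}
It follows that $\mathrm d(Y_n,Y_{n'})\le C_*n^{-c}$ for $n\le n'\le n^{79/78}$. Summing along a sequence of such steps, $Y_n$ converges in law to some $Y$, with $\mathrm d(Y_n,Y)\le C_*n^{-c}$. By \eqref{hub}, $N^{a/2}(H_N^\varphi-\alpha_*)$ converges to $Y$ at a polynomial rate.

The variables $Y_n$ involve neither $\mathsf k$ nor the impurities. The law of $\Phi_1$ is invariant under isometries. Replacing $(A,S)$ by $(\lambda A,\lambda S)$ turns $Y_n$ into $\lambda^{-a/2}Y_{\lambda n}$. So $\mathsf p_{A,S}(s)=\bbP[Y<s]$ has the stated symmetries.

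\textbf{Step 3: Regularity of the limit.} Let $f$ be a bump equal to $\sigma(N)$ on a cylinder whose base contains a neighborhood of $\bbR^2\setminus NS$, with $\|f\|\le C_*$. Take $T=N^{1/20}$ and $h_*=h_*(T,1)$. By \eqref{CM},
\[
\bbP[H^1_N<h_*+s\sigma(N)]=\bbE\big[\one\{H^1_N<h_*\}\,e^{-s\langle f,U\rangle-s^2\|f\|^2/2}\big].
\]
These are entire functions of $s$, bounded by $e^{C_*|s|^2}$, and $C_*$-Lipschitz on $\bbR$. By Montel's theorem their limit $\mathsf p_{A,S}$ is entire, and it is Lipschitz on $\bbR$. An analytic distribution function is strictly increasing, so $\mathsf p_{A,S}$ is a bijection onto $(0,1)$. The Lipschitz bound turns the estimate in the distance $\mathrm d$ into \eqref{conv}, with a smaller $c$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{exponent}]
The field $\varphi$ is ergodic. Suppose that $E^{\ge\alpha_*}$ had an infinite cluster with positive probability. Then for $A=Q(0,1)$ we would get $\bbP[\cD_N^{\alpha_*}]\to0$, contradicting $\mathsf p_{A,S}(0)>0$.

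By \eqref{conv}, $\bbP[\cD_N^\alpha]=\mathsf p_{A,S}((\alpha-\alpha_*)N^{a/2})+o(1)$ as $N\to\infty$, uniformly in $\alpha$. Since $\mathsf p_{A,S}$ is strictly increasing, $(\alpha-\alpha_*)\xi(\alpha)^{a/2}\to s_\pm$ as $\alpha-\alpha_*\to0^\pm$.
\end{proof}

\end{document}
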